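\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,algorithm,algorithmic,hyperref}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\texttt{OPT}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\algseq}{\textsc{Balanced Sequencing}}
\newcommand{\algmain}{\textsc{Accelerated Double Greedy}}

\title{An Optimal Approximation for Unconstrained Submodular Maximization in Polylogarithmically Many Adaptive Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the maximization of a non-negative submodular function, with no constraint, in the adaptive complexity model. There an algorithm is charged one round for each batch of polynomially many function evaluations. The best ratio obtainable with polynomially many evaluations is $1/2$. It is attained by the double greedy algorithm, which decides the $n$ elements one at a time.

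Parallel versions of double greedy reach $1/2-\epsilon$ in $\tilde O(1/\epsilon)$ rounds. It has been open whether a polynomial dependence on $1/\epsilon$ is necessary, as it is for monotone functions under a cardinality constraint. At the other extreme, it has been open whether a constant number of rounds can give exactly $1/2$.

We answer both questions in the negative. A $1/2-\epsilon$ approximation can be found in $O(\log^3(1/\epsilon))$ rounds, and it requires $\Omega(\log(1/\epsilon)/\log\log(1/\epsilon))$ rounds. As a consequence, the optimal ratio $1/2$ is attained, with no loss, in $O(\log^3 n)$ rounds. The algorithm resembles the \emph{adaptive sequencing} technique of Balkanski, Rubinstein and Singer. It gives every element its own cutoff in a random sequence, which lets it correct the errors of a parallel step at a geometric rate.
\end{abstract}

\section{Introduction}

This paper concerns unconstrained submodular maximization in the adaptive complexity model. The model is due to Balkanski and Singer~\cite{BS18} and measures how sequential a black-box algorithm is. The algorithm may evaluate the objective on polynomially many sets at once, and its \emph{adaptivity} is the number of such batches.

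For monotone functions, a ratio within $\epsilon$ of the optimal $1-1/e$ can be obtained in a number of rounds that is polylogarithmic in the size $n$ of the ground set. This holds under a cardinality constraint~\cite{BRS19a,EN19} and under a matroid constraint~\cite{BRS19b,CQ19,ENV19}. All of these bounds are polynomial in $1/\epsilon$. Li, Liu and Vondr\'ak~\cite{LLV20} proved that this is unavoidable: already under a cardinality constraint, the number of rounds must grow polynomially as the ratio approaches $1-1/e$.

\subsection{Unconstrained submodular maximization}

The most basic non-monotone problem is to maximize a non-negative submodular function over all subsets of the ground set. It contains maximum cut and maximum directed cut. Feige, Mirrokni and Vondr\'ak~\cite{FMV11} obtained a $1/3$ approximation non-adaptively, and showed that $1/2+\epsilon$ requires exponentially many queries. The double greedy algorithm of Buchbinder, Feldman, Naor and Schwartz~\cite{BFNS15} attains $1/2$ in $O(n)$ rounds.

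Chen, Feldman and Karbasi~\cite{CFK19} and Ene, Nguyen and Vladu~\cite{ENV18} parallelized double greedy and obtained $1/2-\epsilon$ in $\tilde O(1/\epsilon)$ rounds. To our knowledge this remains the best bound, and no algorithm with polylogarithmic adaptivity is known to reach $1/2$ itself. Li, Liu and Vondr\'ak~\cite{LLV20} showed that on every instance, either one round gives $1/2-\delta$ or $O(1/\delta^2)$ rounds give $1/2+\Omega(\delta^2)$. This excludes a direct analogue of their monotone hard instance. It leaves the worst-case adaptivity anywhere between a constant and $\tilde O(1/\epsilon)$. Recent work on query families fixed in advance~\cite{CUV26,AUV26} concerns the non-adaptive end of the problem.

\begin{center}
\emph{How many adaptive rounds does it take to come within $\epsilon$ of the optimal ratio $1/2$?}
\end{center}

\subsection{Main result}

We determine this number up to a polynomial: it is $(\log(1/\epsilon))^{\Theta(1)}$.

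\begin{theorem*}
For every $\epsilon>0$, a $1/2-\epsilon$ approximation in expectation for unconstrained non-negative submodular maximization can be computed in $O(\log^3(1/\epsilon))$ adaptive rounds with $\mathrm{poly}(n,1/\epsilon)$ queries.
\end{theorem*}

The dependence on $1/\epsilon$ improves exponentially, and the number of rounds does not depend on $n$. We also prove the following.
\begin{itemize}
\item An $O(\log^3 n)$ adaptive algorithm returns, with high probability, a set of value at least $\OPT/2$ (Theorem~\ref{thm:exact}).
\item Every $1/2-\epsilon$ approximation with $2^{o(n)}$ queries needs $\Omega(\log(1/\epsilon)/\log\log(1/\epsilon))$ rounds. In particular, no constant number of rounds gives $1/2$ (Theorem~\ref{thm:lower}).
\end{itemize}

\subsection{Technical overview}

Double greedy accepts or rejects each element with a probability that balances two marginal contributions. One is measured against the accepted elements, and the other against the elements not yet rejected. When many elements are decided together, these probabilities are computed from outdated marginals. Earlier algorithms keep each step so short that the resulting error is negligible, and this is the source of their $1/\epsilon$ rounds.

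Our parallel step resembles adaptive sequencing~\cite{BRS19b}. That technique draws a random sequence, evaluates every element against every prefix in a single round, and keeps a prefix along which most marginals have not yet dropped. Our step differs in two ways. First, each element receives its own cutoff, placed well before the prefix at which its marginals drop by a fixed \emph{constant} fraction. An element that arrives after its cutoff stays undecided. Second, we evaluate the sequence repeatedly, and each time we recompute the acceptance probabilities from the marginals that the previous probabilities produce.

The main observation, in Section~\ref{sec:seq}, is that the cutoffs make this recomputation a contraction. Second derivatives are symmetric and all have the same sign. So the total effect of one element on all the others is bounded by the drop in its own marginals, and its cutoff keeps the relevant part of that drop small. After $O(\log(1/\epsilon))$ evaluations the step is almost free of error.

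Cutoffs can be very short, since an element may stand just before a sharp drop. We measure progress by a potential that looks ahead at $O(\log(1/\epsilon))$ scales. In every step each element either sees its marginals drop or moves a constant fraction of the way towards its next drop. Section~\ref{sec:main} concludes that $O(\log^2(1/\epsilon))$ steps suffice.

The lower bound in Section~\ref{sec:lower} gives each element a hidden string of bits, and each round reveals one more bit. The optimal set is determined by the parity of the string. It is a perfect cut of an underlying graph, and it gains a little more from the directions of the edges. A set that ignores the last bit recovers less than half of that gain.

\subsection{Earlier techniques in the adaptive complexity model}

The quantity $\Omega$ that we track is the potential of~\cite{BFNS15}. Running double greedy on two fractional points, starting slightly inside the cube, and stopping once their gradients nearly agree all come from~\cite{CFK19,ENV18}. Fixed-point iteration over a trajectory is a standard way to parallelize a sequential process, for example in sampling~\cite{SL19,LY22}. There it rests on a smoothness or bounded-influence assumption. We have no such assumption, and the cutoffs take its place.

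Our lower bound reveals its structure one layer per round, as in~\cite{BS18,LLV20}. It hides the deeper layers with the logarithmic smoothing of Vondr\'ak~\cite{Von13}. Its graph resembles the East model~\cite{JE91}. Feige and Jozeph~\cite{FJ15} proved a related one-round limitation: rules that see only the bias of a vertex cannot reach $1/2$ for directed cuts.

\subsection{Preliminaries}

\paragraph{Submodularity.} The function $f:2^N\to\mathbb{R}_+$ satisfies $f(S\cup e)-f(S)\ge f(T\cup e)-f(T)$ for $S\subseteq T$ and $e\notin T$, and $|N|=n$. We fix a maximizer $O$ and write $\OPT=f(O)$. Let $U=\max\{f(\emptyset),\max_e f(e)\}$. Subadditivity gives $U\le\OPT\le nU$, and we assume $U>0$.

\paragraph{Adaptivity.} An algorithm is \emph{$r$-adaptive} if its queries form $r$ batches, each determined by its random bits and the answers to earlier batches. Its output may depend on all the answers.

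\paragraph{The multilinear extension.} For $x\in[0,1]^N$ let $F(x)=\E[f(S)]$, where $S$ contains each $e$ independently with probability $x_e$. Then $0\le F\le \OPT$ and $\partial_eF(x)=\E[f(S\cup e)-f(S\setminus e)]$. All second partial derivatives of $F$ are non-positive. Hence $\nabla F(u)\ge\nabla F(v)$ whenever $u\le v$, and $F$ is concave along non-negative directions. We write $\clip(a)$ for the point of $[1/4,3/4]$ nearest to $a$.

\section{The Sequencing Algorithm}\label{sec:seq}

This section describes one parallel step of double greedy. It has two parameters, an integer $J\ge3$ and a real $\nu>0$. A tilde marks an estimate whose additive error is at most $\zeta=\nu/160$. Appendix~\ref{app:sample} shows how to obtain such estimates by sampling, and in this section we assume that all of them are accurate.

\subsection{Timed random sequences}

The state of the algorithm is a \emph{box} $B=(x,z)$ with $0\le x\le z\le\ones$, and we write $d=z-x$. Element $e$ is accepted with probability $x_e$, rejected with probability $1-z_e$, and undecided with probability $d_e$. For $x\le u\le v\le z$ define
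\[
p_e(u)=d_e\,\partial_eF(u),\qquad q_e(v)=-d_e\,\partial_eF(v),\qquad g_e(u,v)=p_e(u)+q_e(v)\ge0 .
\]
Raising $u$ can only decrease $p_e(u)$, and lowering $v$ can only decrease $q_e(v)$. The \emph{gap} of $e$ is $g_e=g_e(x,z)$. For $t\le1/2$ its \emph{look-ahead gap} is $g_e^t=g_e(x+td,\,z-td)\le g_e$. The total gap is $\Phi(B)=\sum_eg_e$.

\begin{definition}
Let $\theta\in(0,1]^N$ be cutoffs and let $m\in[1/4,3/4]^N$ be biases. In a \textbf{timed random sequence} each undecided element $e$ arrives at an independent uniform time in $[0,1]$. If it arrives by time $\theta_e$, it is accepted with probability $m_e$ and rejected otherwise. The box at time $s$ is
\[
x_e(s)=x_e+m_e\min(s,\theta_e)\,d_e,\qquad z_e(s)=z_e-(1-m_e)\min(s,\theta_e)\,d_e ,
\]
and the sequence ends at $B(\theta,m)=(x(1),z(1))$.
\end{definition}

We call $e$ \emph{active} at time $s$ if $s<\theta_e$. Along the sequence, $p_e$, $q_e$ and $g_e(\cdot,\cdot)$ always use the factor $d_e$ of the starting box. Put $G_e(s)=g_e(x(s),z(s))$, which is non-negative and non-increasing, with $G_e(0)=g_e$. The average marginals of $e$ and their imbalance are
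\[
P_e=\frac1{\theta_e}\int_0^{\theta_e}p_e(x(s))\,ds,\qquad
Q_e=\frac1{\theta_e}\int_0^{\theta_e}q_e(z(s))\,ds,\qquad
\rho_e=(1-m_e)P_e-m_eQ_e .
\]
For fixed cutoffs these are polynomials in $m$.

\subsection{The algorithm}

Let $\T=\{2^{-3},2^{-4},\dots,2^{-J}\}$. The first round finds, for each element, a horizon $h_e$ up to which its gap is nearly constant. The remaining rounds adjust the biases. Estimates of gaps are truncated below at $0$.

\begin{algorithm}[H]
\caption{\algseq}
\begin{algorithmic}
\STATE \textbf{Input:} box $B=(x,z)$
\STATE in one round, estimate $g_e$, $g_e^t$ and $p_e(x)-q_e(z)$ for all $e\in N$ and $t\in\T$
\STATE $w_e\leftarrow\tilde g_e+\nu$
\STATE $m_e\leftarrow3/4$ if the estimate of $p_e(x)-q_e(z)$ is non-negative, and $m_e\leftarrow1/4$ otherwise
\STATE call $e$ \emph{stable} if some $t\in\T$ has $\tilde g_e-\tilde g_e^t\le w_e/20$, and \emph{brittle} otherwise
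\STATE $h_e\leftarrow$ the largest such $t$ if $e$ is stable, and $h_e\leftarrow2^{-J-1}$ if $e$ is brittle
\STATE $\theta_e\leftarrow h_e/16$
\FOR{$J$ iterations}
\STATE in one round, estimate $\rho_e(m)$ for all stable $e$
\STATE $m_e\leftarrow\clip\big((\tilde\rho_e+\tilde g_em_e+\nu/2)/w_e\big)$ for all stable $e$
\ENDFOR
\RETURN $B(\theta,m)$
\end{algorithmic}
\end{algorithm}

We refer to the initial choice of $m_e$ as the \emph{sign rule}. We have $w_e\ge\nu$ and $g_e+\zeta\le w_e\le g_e+2\nu$. Since $2\zeta\le w_e/80$, the horizons satisfy
\begin{align}
g_e-g_e^{h_e}&\le w_e/16 &&\text{if $e$ is stable},\label{eq:stable}\\
g_e-g_e^{2h_e}&\ge w_e/32 &&\text{if $h_e<1/8$}.\label{eq:drop}
\end{align}
In the second case $2h_e$ belongs to $\T$ and fails the test, whether $e$ is stable or brittle.

\subsection{Adaptivity}

One call takes $J+1$ rounds. To bound the number of calls, define for $t\in\T$
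\[
L_t(B)=\frac{F(x+td)+F(z-td)-F(x)-F(z)}{t}=\frac1t\int_0^t\sum_eg_e^{\tau}\,d\tau ,
\qquad
\Psi(B)=\Phi(B)+\sum_{t\in\T}L_t(B).
\]
Each $L_t$ lies between $0$ and $\Phi$, so $\Phi\le\Psi\le J\Phi$.

\begin{lemma}\label{lem:progress}
The box $B'$ returned by \algseq\ satisfies $\Phi(B')\le\Phi(B)$ and $\Psi(B')\le\Psi(B)-2^{-14}\Phi(B)$.
\end{lemma}
\begin{proof}
The new width of $e$ is $(1-\theta_e)d_e$. Hence $\Phi(B')=\sum_e(1-\theta_e)G_e(1)\le\Phi(B)$.

Fix $t\in\T$. The look-ahead points at time $s$ are $u(s)=(1-t)x(s)+tz(s)$ and $v(s)=(1-t)z(s)+tx(s)$. While $e$ is active, $u_e$ rises at speed $(m_e-t)d_e$ and $v_e$ falls at speed $(1-m_e-t)d_e$. Both coefficients are at least $1/8$. So $G_e^t(s):=g_e(u(s),v(s))$ satisfies $G_e^t(s)\le g_e^t$, and it is also at most $G_e(s)$. Omitting the argument $s$ from the points, we get
\begin{align*}
t\,\frac{d}{ds}L_t(x(s),z(s))
&=\sum_{e\text{ active}}\Big[(m_e-t)p_e(u)+(1-m_e-t)q_e(v)-m_ep_e(x)-(1-m_e)q_e(z)\Big]\\
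&=-\sum_{e\text{ active}}\Big[(m_e-t)\big(p_e(x)-p_e(u)\big)+(1-m_e-t)\big(q_e(z)-q_e(v)\big)+tG_e(s)\Big]\\
&\le-\frac18\sum_{e\text{ active}}\big(G_e(s)-G_e^t(s)\big).
\end{align*}
Integrating and summing over $t$ gives
\[
\Psi(B)-\Psi(B')\ge\sum_e\bigg[\big(g_e-(1-\theta_e)G_e(1)\big)+\sum_{t\in\T}\frac1{8t}\int_0^{\theta_e}\big(G_e(s)-G_e^t(s)\big)\,ds\bigg].
\]
All terms are non-negative. We show that the bracket of each $e$ is at least $2^{-14}g_e$.

If $h_e=1/8$, the first term is at least $\theta_eg_e=2^{-7}g_e$. If $G_e(1)\le g_e-w_e/64$, the first term is at least $w_e/64$. In the remaining case take $t=2h_e$. By~\eqref{eq:drop}, for every $s$,
\[
G_e(s)-G_e^t(s)\ge G_e(1)-g_e^t\ge w_e/64 .
\]
So the term of this $t$ is at least $\frac{\theta_e}{8t}\cdot\frac{w_e}{64}=2^{-14}w_e$. Since $w_e\ge g_e$, this covers all cases.
\end{proof}

\subsection{Approximation guarantee}

Let $y$ be the point with $y_e=z_e$ for $e\in O$ and $y_e=x_e$ for $e\notin O$. Define
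\[
\Omega(B)=F(x)+F(z)+2F(y),\qquad \err_e(m)=\max_{\mu\in[1/4,3/4]}(\mu-m_e)\,\rho_e(m)\ \ge 0 .
\]
The first lemma bounds the loss of a step in terms of these errors.

\begin{lemma}\label{lem:value}
For all cutoffs and biases, $\Omega(B(\theta,m))\ge\Omega(B)-4\sum_e\theta_e\,\err_e(m)$.
\end{lemma}
\begin{proof}
Along the sequence, $F(x)+F(z)$ increases by exactly $\sum_e\theta_e\big(m_eP_e+(1-m_e)Q_e\big)$. Since $x(s)\le y(s)\le z(s)$, we have $-q_e(z(s))\le d_e\partial_eF(y(s))\le p_e(x(s))$. Therefore $F(y)$ decreases by at most
\[
\sum_{e\in O}\theta_e(1-m_e)P_e+\sum_{e\notin O}\theta_em_eQ_e .
\]
Fix $e$, drop the subscript, and let $\Gamma=P+Q\ge0$. Then $P=m\Gamma+\rho$ and $Q=(1-m)\Gamma-\rho$. Substituting,
\begin{align*}
2(1-m)P-\big(mP+(1-m)Q\big)&=-(2m-1)^2\Gamma+4(3/4-m)\rho,\\
2mQ-\big(mP+(1-m)Q\big)&=-(2m-1)^2\Gamma+4(1/4-m)\rho .
\end{align*}
Both expressions are at most $4\,\err_e(m)$.
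\end{proof}

The sign rule is crude, but its error is controlled by the gap.

\begin{lemma}\label{lem:sign}
If $m_e$ is given by the sign rule, then $\err_e(m)\le(g_e+\zeta)/2$, whatever the cutoffs and the other biases are.
\end{lemma}
\begin{proof}
Suppose $m_e=3/4$, so that $p_e(x)-q_e(z)\ge-\zeta$. We have $P_e\ge-q_e(z)=p_e(x)-g_e$ and $Q_e\le q_e(z)$. Hence $P_e-Q_e\ge-g_e-\zeta$, and
\[
\rho_e=\tfrac12(P_e-Q_e)-\tfrac14(P_e+Q_e)\ge-(g_e+\zeta).
\]
The claim follows because $\mu-m_e\in[-1/2,0]$. The case $m_e=1/4$ is symmetric.
\end{proof}

We turn to the stable elements. Let $T_e(m)=\rho_e(m)+\tilde g_em_e+\nu/2$. The loop replaces $m_e$ by $\clip(\tilde T_e(m)/w_e)$. Write $\|a\|_w=\sum_ew_e|a_e|$. The next lemma is the heart of the analysis.

\begin{lemma}\label{lem:contract}
If $m,m'\in[1/4,3/4]^N$ agree on the brittle elements, then
\[
\sum_e|T_e(m)-T_e(m')|\le\tfrac12\|m-m'\|_w .
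\]
\end{lemma}
\begin{proof}
By integrating along the segment from $m$ to $m'$, it suffices to prove $\sum_e|\partial T_e/\partial m_a|\le w_a/2$ for every stable $a$ and every vector of biases. From the definition of $T_e$,
\begin{equation}\label{eq:jac}
\sum_e\Big|\frac{\partial T_e}{\partial m_a}\Big|\le|\tilde g_a-P_a-Q_a|+\frac34\sum_e\Big(\Big|\frac{\partial P_e}{\partial m_a}\Big|+\Big|\frac{\partial Q_e}{\partial m_a}\Big|\Big).
\end{equation}
For $s\le h_a$ we have $x(s)\le x+h_ad$ and $z(s)\ge z-h_ad$. So~\eqref{eq:stable} gives
\begin{equation}\label{eq:flat}
g_a-w_a/16\le G_a(s)\le g_a\qquad(s\le h_a).
\end{equation}
The first term of~\eqref{eq:jac} is therefore at most $w_a/16+\zeta\le w_a/8$.

Let $A_e(s)=-d_ed_a\,\partial_e\partial_aF(x(s))\ge0$. This one quantity governs both the effect of $a$ on $e$ and the effect of $e$ on $a$:
\[
\Big|\frac{\partial P_e}{\partial m_a}\Big|=\frac1{\theta_e}\int_0^{\theta_e}A_e(s)\min(s,\theta_a)\,ds,
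\qquad
-\frac{d}{ds}p_a(x(s))=\sum_{e\text{ active}}m_eA_e(s)\ge\frac14\sum_{e\text{ active}}A_e(s).
\]
An active element has $1/\theta_e\le1/s$. Hence
\[
\sum_e\Big|\frac{\partial P_e}{\partial m_a}\Big|\le4\int_0^1\min\Big(1,\frac{\theta_a}s\Big)\Big(-\frac d{ds}p_a(x(s))\Big)ds .
\]
The same argument at $z(s)$, with $1-m_e\ge1/4$, gives the same bound for $Q_e$ in terms of $q_a(z(s))$. We add the two bounds and split the integral at $h_a=16\theta_a$:
\[
\sum_e\Big(\Big|\frac{\partial P_e}{\partial m_a}\Big|+\Big|\frac{\partial Q_e}{\partial m_a}\Big|\Big)
\le4\Big(G_a(0)-G_a(h_a)+\frac{G_a(h_a)-G_a(1)}{16}\Big)\le4\Big(\frac{w_a}{16}+\frac{w_a}{16}\Big).
\]
The last step uses~\eqref{eq:flat} and $0\le G_a\le w_a$. So~\eqref{eq:jac} is at most $w_a/8+3w_a/8=w_a/2$.
\end{proof}

\begin{lemma}\label{lem:loss}
The box $B'$ returned by \algseq\ satisfies $\Omega(B')\ge\Omega(B)-2^{1-J}\Phi(B)-2n\nu$.
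\end{lemma}
\begin{proof}
Let $m^0,\dots,m^J$ be the successive biases, $W=\sum_ew_e$, and $D_i=\|m^i-m^{i-1}\|_w$. Then $D_1\le W/2$. Clipping does not increase distances, so Lemma~\ref{lem:contract} gives $D_{i+1}\le D_i/2+2n\zeta$. Thus $D_J\le2^{-J}W+4n\zeta$.

Let $e$ be stable. Since $m_e^J=\clip(\tilde T_e(m^{J-1})/w_e)$, every $\mu\in[1/4,3/4]$ satisfies
\[
(\mu-m^J_e)\big(\tilde T_e(m^{J-1})-w_em_e^J\big)\le0 .
\]
Also $\rho_e(m^J)=T_e(m^J)-w_em_e^J-\nu(1/2-m_e^J)$. Together these give
\[
\err_e(m^J)\le\tfrac12\big(|T_e(m^J)-T_e(m^{J-1})|+\zeta+\nu/4\big).
\]
By Lemma~\ref{lem:contract}, the errors of the stable elements sum to at most $D_J/4+n\zeta/2+n\nu/8\le(2^{-J}W+n\nu)/4$.

A brittle element has $\theta_e=2^{-J-5}$, and $\err_e\le w_e/2$ by Lemma~\ref{lem:sign}. By Lemma~\ref{lem:value} the total loss is at most $2^{-J}W+n\nu+2^{-J-4}W$. The claim follows from $W\le\Phi(B)+2n\nu$ and $J\ge3$.
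\end{proof}

\section{The Accelerated Double Greedy Algorithm}\label{sec:main}

\subsection{The algorithm}

The full algorithm calls \algseq\ until the total gap is negligible. It then decides all remaining elements at once by the sign rule.

\begin{algorithm}[H]
\caption{\algmain}
\begin{algorithmic}
\STATE \textbf{Input:} function $f$, accuracy $\epsilon\in(0,1/8]$
\STATE $J\leftarrow\lceil3\log_2(1/\epsilon)\rceil$, \ $R\leftarrow2^{14}J^2$, \ $\nu\leftarrow\epsilon U/(nR)$
\STATE $B\leftarrow(\epsilon\ones,(1-\epsilon)\ones)$
\FOR{$R$ iterations}
\STATE $B\leftarrow\algseq(B)$
\ENDFOR
\STATE choose $m$ by the sign rule for $B$
\RETURN the single point $x^\star$ of the box $B(\ones,m)$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

\begin{theorem}\label{thm:main}
\algmain\ is $O(\log^3(1/\epsilon))$ adaptive. With $\mathrm{poly}(n,1/\epsilon,\log(1/\delta))$ queries and with probability at least $1-\delta$, it returns a point $x^\star$ such that
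\[
F(x^\star)\ge\Big(\frac12-O(\epsilon)\Big)\OPT+\frac{f(\emptyset)+f(N)}4 .
\]
\end{theorem}
\begin{proof}
The number of rounds is $R(J+1)+2$, including one round to find $U$. By Appendix~\ref{app:sample} all estimates are accurate with probability $1-\delta$, and we condition on this event. Let $B_i$ be the box after $i$ calls.

We first bound the initial potentials, using concavity along non-negative directions and $F\ge0$. We have $F(\epsilon\ones)\ge(1-\epsilon)f(\emptyset)$ and $F((1-\epsilon)\ones)\ge(1-\epsilon)f(N)$. The initial $y$ equals $\epsilon\ones+(1-\epsilon)y'$ with $y'=\frac{1-2\epsilon}{1-\epsilon}\ones_O$. So $F(y)\ge(1-\epsilon)F(y')\ge(1-2\epsilon)\OPT$, and
\[
\Omega(B_0)\ge2\,\OPT+f(\emptyset)+f(N)-6\epsilon\,\OPT .
\]
Concavity of $t\mapsto F(t\ones)$ also bounds its slope by $\OPT/\epsilon$ at $t=\epsilon$, and from below by $-\OPT/\epsilon$ at $t=1-\epsilon$. Hence $\Phi(B_0)\le2\,\OPT/\epsilon$.

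By Lemma~\ref{lem:progress} and $\Psi\le J\Phi$, each call multiplies $\Psi$ by at most $1-2^{-14}/J$. Since $Je^{-J}\le\frac32\cdot 2^{-J}\le\frac32\epsilon^3$,
\[
\Phi(B_R)\le\Psi(B_R)\le e^{-J}\cdot J\cdot2\,\OPT/\epsilon\le\epsilon\,\OPT .
\]
The total gap never increases. So by Lemma~\ref{lem:loss} the $R$ calls decrease $\Omega$ by at most
\[
R\big(2^{1-J}\Phi(B_0)+2n\nu\big)\le(4R\epsilon^2+2\epsilon)\,\OPT=O(\epsilon)\,\OPT,
\]
where we use $R\epsilon=O(1)$. By Lemmas~\ref{lem:value} and~\ref{lem:sign}, the last step decreases $\Omega$ by at most $2(\Phi(B_R)+n\zeta)=O(\epsilon)\OPT$. The final box is a single point, so its value of $\Omega$ is $4F(x^\star)$.
\end{proof}

The theorem stated in the introduction follows by taking $\delta=\epsilon$, sampling a set from $x^\star$, and rescaling $\epsilon$. We can also afford $\epsilon=\Theta(1/n)$. The term $f(\emptyset)/4$ then pays for the remaining loss.

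\begin{theorem}\label{thm:exact}
There is an $O(\log^3n)$ adaptive algorithm with $\mathrm{poly}(n)$ queries that, with probability at least $1-2e^{-n}$, returns a set of value at least $\big(\frac12+\frac1{16n}\big)\OPT$.
\end{theorem}
\begin{proof}
For all $e\in N$ in parallel, run \algmain\ on the function $S\mapsto f(S\cup e)$ over $N\setminus e$. Use $\delta=e^{-n}$ and $\epsilon=c/n$ for a small constant $c$. Sample $16n^2$ sets from each resulting point and add $e$ to them. In one more round, return the best of these sets and $\emptyset$.

If $O=\emptyset$ we are done. Otherwise subadditivity gives an $e\in O$ with $f(e)\ge\OPT/n$. The function of this run has maximum $\OPT$ and has value $f(e)$ on the empty set. By Theorem~\ref{thm:main}, with probability $1-e^{-n}$ its point has value at least $(\frac12+\frac1{8n})\OPT$. No set has value above $\OPT$, so each sample reaches $(\frac12+\frac1{16n})\OPT$ with probability at least $\frac1{16n}$. All $16n^2$ samples fail with probability at most $e^{-n}$.
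\end{proof}

\section{A Lower Bound on the Number of Rounds}\label{sec:lower}

We now show that the error can decrease only slightly faster than exponentially in the number of rounds.

\begin{theorem}\label{thm:lower}
Let $r\ge1$, $\ell=r+3$ and $\eta=(8\ell+1)^{-(\ell-1)}$. No $r$-adaptive randomized algorithm with $2^{o(n)}$ queries has an expected approximation ratio better than $1/2-\eta^2/4$. Consequently, a ratio of $1/2-\epsilon$ requires $\Omega(\log(1/\epsilon)/\log\log(1/\epsilon))$ rounds.
\end{theorem}

\subsection{The hard instance}

Let $\Sigma=\{\pm1\}^\ell$ be the set of \emph{types}, and put $a=1/(4\ell+1)$. Let $\pi$ be the product distribution on $\Sigma$ in which $\sigma_1$ is uniform and $\Pr[\sigma_j=1]=1/(2-a)$ for $j\ge2$. Inner products and norms of functions on $\Sigma$ are taken with respect to $\pi$. Let $\Pi_j$ denote conditional expectation given the first $j$ bits.

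Consider the following random step $\sigma\to\sigma'$. Scan $j=1,\dots,\ell-1$. Whenever $\sigma_{j+1}=1$, with probability $a$ flip bit $j$ and stop. If the scan ends without a flip, flip bit $\ell$. Let $K\phi(\sigma)=\E[\phi(\sigma')\mid\sigma]$. Exactly one bit flips in every step, so the parity $\chi(\sigma)=\sigma_1\cdots\sigma_\ell$ satisfies $K\chi=-\chi$.

\begin{lemma}\label{lem:walk}
The step is reversible with respect to $\pi$. If $\phi$ depends only on the first $j\le\ell-1$ bits, then $K\phi$ depends only on the first $j+1$ bits, and $\langle\phi,K\phi\rangle\ge\frac12\|\phi\|^2$.
\end{lemma}
\begin{proof}
Consider the probability of starting at $\sigma\sim\pi$ and flipping bit $j$. For $j=1$ it does not depend on $\sigma_1$. For $j\ge2$ it depends on $\sigma_j$ only through the product of two factors: the probability of $\sigma_j$, and the probability that the scan passes position $j-1$ once it reaches it. This product is $\frac{1-a}{2-a}$ for both values of $\sigma_j$, which proves reversibility.

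The probability of flipping bit $i\le j$ depends only on the first $i+1$ bits, and the other flips leave $\phi$ unchanged. This proves the second claim.

From every type, bit $\ell$ is flipped with probability at least $1-\ell a\ge3/4$, and then $\phi(\sigma)\phi(\sigma')=\phi(\sigma)^2$. For the other flips use $\phi(\sigma)\phi(\sigma')\ge-(\phi(\sigma)^2+\phi(\sigma')^2)/2$ and reversibility. This gives $\langle\phi,K\phi\rangle\ge(\frac34-\frac14)\|\phi\|^2$.
\end{proof}

For $x\in[0,1]^\Sigma$ define the directed cut function
\[
H(x)=\E_{\sigma\sim\pi,\ \sigma\to\sigma'}\Big[\big(1+\eta\,\sigma_1\,\mathbb{I}[\sigma_1'\ne\sigma_1]\big)\,x_\sigma(1-x_{\sigma'})\Big].
\]
It is non-negative and its second partial derivatives are non-positive. The same holds for $H_j(x):=H(\Pi_jx)$, because $\Pi_j$ has non-negative entries. Put $\xi=2x-\ones$ and $b(\sigma)=a\,\sigma_1\,\mathbb{I}[\sigma_2=1]$. Expanding the product and using reversibility,
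\begin{equation}\label{eq:H}
H(x)=\frac14-\frac14\langle\xi,K\xi\rangle+\frac\eta2\langle b,\xi\rangle .
\end{equation}
For $j\ge2$ we have $\E[\sigma_j]=\frac a{2-a}=\frac1{8\ell+1}$. Hence $\langle b,\chi\rangle=\big(\frac a{2-a}\big)^{\ell-1}=\eta$. So the indicator $x^{\mathrm{opt}}=(\ones+\chi)/2$ of even parity has
\begin{equation}\label{eq:opt}
H(x^{\mathrm{opt}})=\frac12+\frac{\eta^2}2 .
\end{equation}
On the other hand, Lemma~\ref{lem:walk} and $\|b\|\le a\le1/17$ give, for every $j\le\ell-1$ and every $x$,
\begin{equation}\label{eq:alg}
H_j(x)\le\frac14-\frac18\|\Pi_j\xi\|^2+\frac\eta2\|b\|\,\|\Pi_j\xi\|\le\frac14+\frac{\eta^2\|b\|^2}2\le\frac14+\frac{\eta^2}{64}.
\end{equation}

\subsection{Analysis}

An exact oracle for $H$ would reveal all the bits at once, through the small random fluctuations of a query. The next lemma removes these fluctuations. Its proof is in Appendix~\ref{app:smooth}.

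\begin{lemma}\label{lem:smooth}
There are $\tau>0$ and a smooth function $\hat H:[0,1]^\Sigma\to\mathbb{R}_+$ with non-positive second partial derivatives such that $\hat H(x^{\mathrm{opt}})\ge\frac12+\frac{\eta^2}2$ and the following holds. Call $x$ \emph{$j$-flat} if $\|x-\Pi_jx\|_\infty\le\tau$. For each $1\le j\le\ell-2$ there is a function $\hat H_j$ such that every $j$-flat $x$ satisfies
\[
\hat H(x)=\hat H_j(\Pi_{j+1}x)\le\frac14+\frac{\eta^2}{32}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $n$ large, with every $n\pi(\sigma)$ an integer. Partition $N$ uniformly at random into classes $N_\sigma$ of sizes $n\pi(\sigma)$. Let $x(S)_\sigma=|S\cap N_\sigma|/|N_\sigma|$ and $f(S)=\hat H(x(S))$. This function is non-negative and submodular, and $\OPT\ge\frac12+\frac{\eta^2}2$. The vector $\Pi_jx(S)$ records the density of $S$ among the elements with each $j$-bit prefix. It is therefore determined by $S$ and the first $j$ bits of the elements.

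Fix the random bits of the algorithm. Run it against an idealized oracle, which answers a query $S$ of round $j$ with $\hat H_j(\Pi_{j+1}x(S))$. By induction, the queries of round $j$ are determined by the first $j$ bits of the elements, and the output is determined by the first $r+1$ bits.

Conditioned on the first $j$ bits, each prefix class is split uniformly at random into its types. By Hoeffding's inequality for sampling without replacement, a fixed set fails to be $j$-flat with probability $e^{-\Omega(n)}$, where the constant depends only on $r$. Take a union bound over the $2^{o(n)}$ queries. With probability $1-o(1)$, every query of round $j$ is $j$-flat, for every $j$, and the output is $(r+1)$-flat.

On this event the idealized oracle agrees with $f$, so the real execution is identical. Since $r+1=\ell-2$, the output then has value at most $\frac14+\frac{\eta^2}{32}$. As $\hat H$ is bounded, the expected value of the output is at most $\frac14+\frac{\eta^2}{16}$ for large $n$. The same bound holds for some fixed partition, in expectation over the bits of the algorithm. On that instance the ratio is at most
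\[
\frac{1/4+\eta^2/16}{1/2+\eta^2/2}\le\frac12-\frac{\eta^2}4 .
\]
The last claim of the theorem follows from $\eta=2^{-O(\ell\log\ell)}$.
\end{proof}

The exponent of $\log(1/\epsilon)$ lies between $1-o(1)$ and $3$, and we leave its value open. The lower bound fixes $\epsilon$ and lets $n$ grow, so it does not show that Theorem~\ref{thm:exact} is close to tight as a function of $n$. Our query complexity is polynomial, whereas that of~\cite{CFK19} is linear in $n$ for fixed $\epsilon$.

\appendix
\section*{Appendix}

\section{Missing Details from Section~\ref{sec:seq}}\label{app:sample}

Every estimated quantity is a sum of two terms of the form $c\,\E[f(S\cup e)-f(S\setminus e)]$ with $|c|\le1$. The set $S$ can be drawn without querying $f$. For a gap, or for $p_e(x)-q_e(z)$, it is drawn from a known point of the cube. For $\rho_e$, we first draw $s$ uniformly from $[0,\theta_e]$ and then draw $S$ from $x(s)$ or $z(s)$. Thus all the estimates of one round use a single batch of queries.

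A sample has absolute value at most $2\,\OPT\le2nU$. The algorithm makes $M=O(nJR)$ estimates in total, each from fresh samples. By Hoeffding's inequality, $O\big((nU/\zeta)^2\log(M/\delta)\big)$ samples give additive error at most $\zeta$ with probability $1-\delta/M$, conditioned on all earlier rounds. A union bound makes all estimates accurate with probability $1-\delta$. Since $nU/\zeta=160n^2R/\epsilon$, the number of queries is $\mathrm{poly}(n,1/\epsilon,\log(1/\delta))$.

\section{Missing Proofs from Section~\ref{sec:lower}}\label{app:smooth}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Throughout, $C$ denotes constants that depend only on $\ell$. For $2\le i\le\ell$ let $\Delta_i=\Pi_i\xi-\Pi_{i-1}\xi$. These functions are mutually orthogonal, and each is linear in $x$. Let $E_i=\sum_{k\ge i}\|\Delta_k\|^2$.

\emph{The increments are quadratic.} For $2\le i\le\ell-1$ let $D_i=H_{i+1}-H_i$. The function $b$ depends only on the first two bits. By Lemma~\ref{lem:walk}, $K\Pi_{i-1}\xi$ depends only on the first $i$ bits. Both are therefore orthogonal to $\Delta_{i+1}$. As $K$ is self-adjoint,~\eqref{eq:H} gives
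\[
D_i=-\tfrac14\langle\Delta_{i+1},K\Delta_{i+1}\rangle-\tfrac12\langle\Delta_i,K\Delta_{i+1}\rangle .
\]
In particular $|D_i|\le CE_i$ and $|\nabla D_i|\le C\sqrt{E_i}$.

\emph{The construction.} Let $\tau>0$ be small and put $s=4\tau^2$. Choose a smooth convex function $\vartheta$ that vanishes on $[0,s]$, equals $u-2s$ for $u\ge3s$, and has $\vartheta''\le C/s$. Then $0\le\vartheta'\le1$ and $\vartheta(u)\ge u-2s$ for all $u$. Let
\[
\psi_i=\sum_{k\ge i}\vartheta(\|\Delta_k\|^2).
\]
We have $\psi_i\ge E_i-2\ell s$ and $|\nabla\psi_i|\le C\sqrt{E_i}$. Since $u\,\vartheta''(u)\le C$, we also have $|\nabla^2\psi_i|\le C$.

Fix a smooth non-decreasing function $\kappa$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $\lambda(u)=\kappa\big(\ln(u/s)/\ln(1/(2s))\big)$, with $\lambda(0)=0$. Then $\lambda=0$ on $[0,s]$ and $\lambda=1$ on $[1/2,\infty)$. Moreover $|u\lambda'(u)|+|u^2\lambda''(u)|\le\gamma$, where $\gamma=O(1/\ln(1/s))$. With $X=\E_{\sigma\sim\pi}[x_\sigma]$ and a constant $C_0$ to be chosen, define
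\[
\hat H=H_2+\sum_{i=2}^{\ell-1}\lambda(\psi_i)\,D_i+C_0\gamma\,X(1-X).
\]
Write $\lambda_i=\lambda(\psi_i)$ for $2\le i\le\ell-1$, and set $\lambda_1=1$ and $\lambda_\ell=0$. This sequence is non-increasing. So the first two terms of $\hat H$ form the convex combination
\begin{equation}\label{eq:convex}
\sum_{i=2}^{\ell}(\lambda_{i-1}-\lambda_i)H_i ,
\end{equation}
and $\hat H\ge0$.

\emph{Second derivatives.} The Hessian of~\eqref{eq:convex} is the same convex combination of the Hessians of the $H_i$, whose entries are non-positive, plus
\[
\sum_{i=2}^{\ell-1}\Big[D_i\big(\lambda''\,\nabla\psi_i\nabla\psi_i^\top+\lambda'\,\nabla^2\psi_i\big)+\lambda'\big(\nabla\psi_i\nabla D_i^\top+\nabla D_i\nabla\psi_i^\top\big)\Big].
\]
Here $\lambda'$ and $\lambda''$ are evaluated at $\psi_i$. The $i$-th term vanishes unless $\psi_i\ge s$, and in that case $E_i\le(2\ell+1)\psi_i$. By the bounds above, every entry of the sum is at most $C\gamma$, with $C$ independent of $\tau$. The Hessian of $X(1-X)$ has entries $-2\pi(\sigma)\pi(\sigma')$. So a large enough $C_0$, depending only on $\ell$, makes all second partial derivatives of $\hat H$ non-positive. Now fix $\tau$ so small that $s\le1/8$ and $C_0\gamma/4\le\eta^2/64$.

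\emph{Values.} At $x^{\mathrm{opt}}$ we have $\|\Delta_\ell\|^2=1-(8\ell+1)^{-2}$. Hence $\psi_i\ge1/2$ for every $i$, and~\eqref{eq:convex} equals $H_\ell=H$. So $\hat H(x^{\mathrm{opt}})\ge\frac12+\frac{\eta^2}2$ by~\eqref{eq:opt}.

Finally let $x$ be $j$-flat, with $1\le j\le\ell-2$. For $k>j$ we have $\|\Delta_k\|^2\le\|\xi-\Pi_j\xi\|^2\le4\tau^2=s$, so $\vartheta(\|\Delta_k\|^2)=0$. Therefore $\lambda_i=0$ for $i>j$, and
\[
\hat H(x)=H_2+\sum_{i=2}^{j}\lambda\Big(\sum_{k=i}^{j}\vartheta(\|\Delta_k\|^2)\Big)D_i+C_0\gamma\,X(1-X).
\]
The right-hand side is a function of $\Pi_{j+1}x$, and we take it as $\hat H_j$. In~\eqref{eq:convex} only the $H_i$ with $i\le j+1\le\ell-1$ have positive weight. By~\eqref{eq:alg}, $\hat H(x)\le\frac14+\frac{\eta^2}{64}+\frac{\eta^2}{64}$.
\end{proof}

\end{document}
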